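\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\G{\mathbf{G}}
\newcommand\bH{\mathbf{H}}
\newcommand\bL{\mathbf{L}}
\newcommand\bN{\mathbf{N}}
\newcommand\bP{\mathbf{P}}
\newcommand\bS{\mathbf{S}}
\newcommand\bT{\mathbf{T}}
\newcommand\cF{\mathcal{F}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fk{\mathfrak{k}}
\newcommand\fl{\mathfrak{l}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fs{\mathfrak{s}}
\newcommand\SL{\operatorname{SL}}
\newcommand\SO{\operatorname{SO}}
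\newcommand\Ad{\operatorname{Ad}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Gal{\operatorname{Gal}}

\begin{document}

\title[Strongly dense free subgroups over arbitrary fields]{Strongly dense free subgroups over arbitrary fields and in Zariski dense groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nonabelian free subgroup of a semisimple algebraic group $\G$ is \emph{strongly dense} if each of its nonabelian subgroups is Zariski dense. We prove that $\G(k)$ has such a subgroup whenever the field $k$ is not algebraic over a finite field, as Breuillard, Green, Guralnick and Tao suggested. We also find such subgroups inside many prescribed Zariski dense groups. These include $\SL_n(\Z)$, all Zariski dense subgroups of split real groups, and all Zariski dense subgroups of simple groups in characteristic zero whose adjoint trace field is not totally real.
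\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}\label{sec:intro}

By the Tits alternative \cite{tits}, every finitely generated Zariski dense subgroup of a semisimple algebraic group $\G$ contains a nonabelian free group. Breuillard, Green, Guralnick and Tao \cite{bggt} asked for much more of the free group. They call it \emph{strongly dense} if any two non-commuting elements of it generate a dense\footnote{Dense always means Zariski dense over the algebraic closure. This notion is insensitive to field extension. Semisimple groups are connected and nontrivial, and free groups are nonabelian.} subgroup of $\G$. They proved that such subgroups exist over uncountable algebraically closed fields, and more generally over fields of infinite transcendence degree. They left aside type $C_2$ in characteristic $3$, and returned to it in \cite{bggt2}.

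The best result so far is due to Breuillard, Guralnick and Larsen \cite{bgl}. It covers split groups over fields of transcendence degree at least $1$ in characteristic zero, and at least $2$ in positive characteristic. Their proof starts from special examples over global fields, built from division algebras of prime degree, and needs one more parameter to pass to general $\G$. In another direction, Long, Reid and Wolff \cite{lrw} and Jung \cite{jung} showed that generic Hitchin representations in various split real groups are strongly dense. These arguments do not reach a general semisimple group over $\Q$ or $\F_p(t)$, or a given countable group such as $\SL_n(\Z)$.

Our first theorem determines the exact range of fields. It confirms the suggestion made at the end of \cite[\S4]{bggt}.

\begin{theorem}[Existence over arbitrary fields]\label{thm:fields}
Let $\G$ be a semisimple algebraic group over a field $k$. Then $\G(k)$ contains a strongly dense free subgroup if and only if $k$ is not algebraic over a finite field.
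\end{theorem}

The group need not be split, and no type or characteristic is excluded. The condition on $k$ is necessary because $\G(\overline{\F}_p)$ is locally finite. Every non-commuting pair in a strongly dense free group generates another such group, so the generating pairs are automatically dense in $\G\times\G$.

We deduce Theorem \ref{thm:fields} from a statement about dense subgroups. Let $K$ be an algebraically closed field with an absolute value, and let $p$ be its characteristic exponent, so that $p=1$ in characteristic zero. An element $g\in\G(K)$ is \emph{loxodromic} if it lies in a maximal torus and $|\alpha(g)|\neq1$ for every root $\alpha$ of that torus. We call such an element \emph{unbalanced} if
\[
\log|\alpha(g)|\,/\,\log|\alpha'(g)|\notin p^{\Z}
\]
whenever $\alpha$ and $\alpha'$ are roots of two different simple factors of type $A_1$. If $\G$ has at most one such factor, every loxodromic element is unbalanced.

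\begin{theorem}[Strongly dense ping-pong]\label{thm:lox}
Let $\G$ be semisimple over $K$, and let $\Gamma\leq\G(K)$ be a dense subgroup containing an unbalanced loxodromic element $g$. Then there is $\gamma\in\Gamma$ such that, for all large $n$, the elements $g^n$ and $\gamma g^n\gamma^{-1}$ freely generate a strongly dense subgroup.
\end{theorem}

Problem 1 of \cite{bggt} asks whether every finitely generated dense subgroup of a semisimple group contains a strongly dense free subgroup. Theorem \ref{thm:lox} and a real variant of it give a positive answer in the following cases.

\begin{theorem}[Dense subgroups]\label{thm:dense}
Let $\Gamma$ be a dense subgroup of a semisimple group $\G$. Then $\Gamma$ contains a strongly dense free subgroup in each of the following situations.
\begin{enumerate}
\item[(i)] The characteristic is zero, $\G$ is absolutely simple, and $\tr\Ad(\gamma)$ is not a totally real algebraic number for some $\gamma\in\Gamma$.
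\item[(ii)] $\G$ is quasi-split over $\R$, $\Gamma\leq\G(\R)$, and the Lie algebra of $\G(\R)$ has no ideal isomorphic to $\mathfrak{sl}_2(\C)$.
\item[(iii)] $\G$ is defined over $\R$, $\Gamma\leq\G(\R)$, and the Lie algebra of $\G(\R)$ is simple of real rank $d\geq3$, other than $\mathfrak{so}(r,d)$, $\mathfrak{su}(r,d)$ or $\mathfrak{sp}(r,d)$ with $r>2d$.
\item[(iv)] $\G=\SL_3$, in any characteristic, and $\Gamma$ is finitely generated.
\end{enumerate}
\end{theorem}

In particular, (ii) applies to $\SL_n(\Z)$, to $\operatorname{Sp}_{2n}(\Z)$, and to all their dense subgroups, however thin.

The difficulty in these results is that density must be checked for infinitely many subgroups at once. We reduce this to one condition on triples of flags. A free group can move any three distinct points of its boundary to three points that begin with different letters. For a ping-pong group, every triple of limit flags is therefore equivalent to a triple close to one of finitely many that we are free to choose. So \emph{all} triples of limit flags can be made generic. We then show that a single generic triple in the limit set of a subgroup forces that subgroup to be dense. The proof of Theorem \ref{thm:lox} uses neither the results of \cite{bggt,bgl}, nor the dominance of word maps, nor any classification of maximal subgroups.

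Several ingredients have precedents. The ping-pong estimates are of the kind found in Tits \cite{tits} and Benoist \cite{benoist}. Invariants of triples of flags are central to the work of Fock and Goncharov \cite{fg}. The closest earlier argument that we know is that of Sambarino \cite{sambarino}, who restricts the Zariski closure of a subgroup of a split real group using one positive triple in its limit set. The comparison of simple roots in Section \ref{sec:overgroups} is in the same spirit. Overgroups of regular unipotent elements were studied by Saxl and Seitz \cite{ss}, but we do not need their results.

We do not solve Problem 1 in full, and we close the introduction with two cases that show what is missing.

\medskip\noindent\emph{Problem.} Does $\SO(4,1;\Z)$ contain a strongly dense free subgroup? Does $\SL_2(\Z[i])$, embedded in $\SL_2\times\SL_2$ by $\gamma\mapsto(\gamma,\bar\gamma)$? Any three points of a sphere lie on a circle, so triples cannot rule out Fuchsian subgroups here. The families excluded in (iii) are similar: when $r>2d$, three maximal isotropic subspaces never span the whole space.

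\section{Strongly dense ping-pong groups}\label{sec:pingpong}

We treat two settings together.
\begin{itemize}
\item[(A)] $K$ is algebraically closed and complete for an absolute value.
\item[(R)] $K=\R$.
\end{itemize}
It suffices to prove Theorem \ref{thm:lox} in setting (A), since the completion of an algebraically closed valued field is algebraically closed. Setting (R) is needed only for Theorem \ref{thm:dense}(iii).

Bold letters denote algebraic $K$-groups and plain letters their $K$-points. Let $\bT$ be a maximal split torus of $\G$, with centralizer $\bL$. Let $\bP=\bL\bN$ and $\bP^-=\bL\bN^-$ be opposite minimal parabolic subgroups, and let $\Delta$ be the set of simple (restricted) roots.

In setting (A) we have $L=T$, and we put $\ell_\alpha(t)=\log|\alpha(t)|$. In setting (R) we have $L=M\times A$ with $M$ compact and $A$ the identity component of $T$, and we put $\ell_\alpha(ma)=\log\alpha(a)$. In both settings $\ell_\alpha\colon L\to\R$ is a homomorphism. Write
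\[
L^+=\{t\in L:\ell_\alpha(t)>0\text{ for all }\alpha\in\Delta\}.
\]
An element of $N$ is \emph{regular} if its component at each simple root is nonzero. In setting (R) we take the components of its logarithm. Regular elements of $N^-$ are defined in the same way.

The algebraic input consists of two propositions, which are proved in Sections \ref{sec:overgroups} and \ref{sec:real}. A simple root is \emph{isolated} if it has no neighbour in the Dynkin diagram.

\begin{proposition}\label{prop:A}
In setting \textup{(A)}, let $C\geq1$. There is a nonempty Zariski open set $\Omega\subset N$ of regular elements, stable under conjugation by $L$, with the following property. Let $\bH$ be a connected closed subgroup containing an element of $\Omega$, a regular element of $N^-$, and an element $h\in L^+$ such that
\begin{enumerate}
\item[(a)] $\ell_\alpha(h)\leq C\ell_{\alpha'}(h)$ for all $\alpha,\alpha'\in\Delta$;
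\item[(b)] $\ell_\alpha(h)/\ell_{\alpha'}(h)\notin p^{\Z}$ for all distinct isolated $\alpha,\alpha'\in\Delta$.
\end{enumerate}
Then $\bH=\G$.
\end{proposition}

\begin{proposition}\label{prop:R}
In setting \textup{(R)}, let $\G$ be as in Theorem \textup{\ref{thm:dense}(iii)} and not quasi-split. There is a nonempty Zariski open set $\Omega\subset N$ of regular elements, stable under conjugation by $L$, with the following property. Every connected algebraic $\R$-subgroup containing an element of $\Omega$, a regular element of $N^-$, and an element of $L^+$ is equal to $\G$.
\end{proposition}

Assuming these, we prove the following. In setting (A) it is Theorem \ref{thm:lox}, after conjugating $g$ into $L^+$.

\begin{theorem}\label{thm:both}
Let $\Gamma\leq G$ be dense and let $g\in\Gamma\cap L^+$. In setting \textup{(A)} assume that $g$ is unbalanced. In setting \textup{(R)} assume that $\G$ is as in Proposition \textup{\ref{prop:R}}. Then there is $\gamma\in\Gamma$ such that $g^n$ and $\gamma g^n\gamma^{-1}$ freely generate a strongly dense subgroup for all large $n$.
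\end{theorem}

There are four steps. In Step 1 we define generic triples of flags and choose $\gamma$. In Step 2 we show that all triples of attracting flags in the ping-pong group are generic. In Step 3 we extract unipotent elements from a Zariski closure. In Step 4 we apply the propositions.

Fix $\Omega$ as in the relevant proposition. In setting (A) take
\[
C=2\max_{\alpha\in\Delta}\ell_\alpha(g)\big/\min_{\alpha\in\Delta}\ell_\alpha(g).
\]

\medskip\noindent\emph{Step 1: generic triples.}
Let $\cF=G/P$ be the set of flags, with base point $o$. Let $\omega\in G$ represent the longest element $w_0$ of the Weyl group. Put $o^-=\omega o$ and $\iota=-w_0$, so that $\iota$ permutes $\Delta$. The stabilizer of $o^-$ is $P^-$, and $\omega o^-=o$. Two flags are \emph{opposite} if they form a pair in the $G$-orbit of $(o,o^-)$. The stabilizer of this pair is $L$. The flags opposite to $o$ form the open cell $No^-\cong N$, and those opposite to $o^-$ form $N^-o\cong N^-$.

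Call a triple of flags \emph{good} if it lies in the $G$-orbit of $(o,o^-,uo^-)$ for some $u\in\Omega$. Since $\Omega$ is $L$-stable, a triple $(vo,vu_1o^-,vu_2o^-)$ with $v\in N^-$ and $u_1,u_2\in N$ is good exactly when $u_1^{-1}u_2\in\Omega$. Triples of this form make up a Zariski open chart of $\cF^3$, and its translates cover the good triples. So the good triples form a nonempty Zariski open set.

Call a triple \emph{generic} if all its permutations are good. As $\cF^3$ is irreducible, this is again a nonempty, Zariski open, $G$-invariant condition. Hence
\[
Z=\{z\in\cF:(o,o^-,z)\text{ is generic}\}
\]
is nonempty and Zariski open. By density we can choose $\gamma\in\Gamma$ such that $\gamma^{\pm1}o$ and $\gamma^{\pm1}o^-$ all lie in $Z$. Then
\begin{equation}\label{eq:four}
\text{any three of }o,\ o^-,\ \gamma o,\ \gamma o^-\text{ form a generic triple.}
\end{equation}
In particular these four flags are pairwise opposite.

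\medskip\noindent\emph{Step 2: ping-pong.}
Suppose that $h=ctc^{-1}$ with $c\in G$ and $t\in L^+$. Then $c$ is determined by $h$ up to right multiplication by $L$, so we may define $h^+=co$ and $h^-=co^-$. These flags are equivariant under conjugation, and $h^-=(h^{-1})^+$. For a nontrivial element $h$ of a free group, let $h^\infty$ be the infinite reduced word $\lim_{j\to\infty}h^j$.

\begin{lemma}\label{lem:pp}
There is a constant $c_0$ such that, for all large $n$, the elements $a=g^n$ and $b=\gamma g^n\gamma^{-1}$ freely generate a group $F$ with the following properties.
\begin{enumerate}
\item[(i)] Each nontrivial $h\in F$ is conjugate in $G$ to some $t\in L^+$. There are $m\geq1$ and $\vartheta\in[0,1]$ such that, for all $\alpha\in\Delta$,
\[
\Big|\frac{\ell_\alpha(t)}{mn}-\vartheta\,\ell_\alpha(g)-(1-\vartheta)\,\ell_{\iota\alpha}(g)\Big|\leq\frac{c_0}{n}.
\]
\item[(ii)] If $h_1,h_2,h_3\in F$ are nontrivial and $h_1^\infty,h_2^\infty,h_3^\infty$ are distinct, then $(h_1^+,h_2^+,h_3^+)$ is generic.
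\end{enumerate}
\end{lemma}

\begin{proof}
Write each of the four letters $s$ as $c_st_sc_s^{-1}$, where
\begin{gather*}
c_a=1,\qquad c_{a^{-1}}=\omega,\qquad c_b=\gamma,\qquad c_{b^{-1}}=\gamma\omega,\\
t_a=t_b=g^n,\qquad t_{a^{-1}}=t_{b^{-1}}=\omega^{-1}g^{-n}\omega .
\end{gather*}
Thus $\ell_\alpha(t_s)$ is $n\ell_\alpha(g)$ or $n\ell_{\iota\alpha}(g)$, and $c_s$ does not depend on $n$. If $s'\neq s^{-1}$, then $c_{s'}o$ is opposite to $c_{s^{-1}}o=c_so^-$. This means that $c_s^{-1}c_{s'}\in N^-LN$.

Identify $N^-$ with a normed $K$-vector space on which $L$ acts linearly by conjugation. In setting (A) use root coordinates and the maximum norm. In setting (R) use the logarithm and an $M$-invariant Euclidean norm for which the root spaces are orthogonal. Then $t\in L^+$ acts with norm at most $\max_{\alpha\in\Delta}e^{-\ell_\alpha(t)}$.

Let $D$ be a small closed ball about the identity of $N^-$. For $s'\neq s^{-1}$ and $v\in D$ we can write
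\[
c_s^{-1}c_{s'}v\in\phi_{s,s'}(v)\,\tau_{s,s'}(v)\,N,\qquad\phi_{s,s'}(v)\in N^-,\quad\tau_{s,s'}(v)\in L.
\]
The maps $\phi_{s,s'}$ and $\tau_{s,s'}$ are rational and regular at the identity. So for $D$ small enough the $\phi_{s,s'}$ are bounded and Lipschitz on $D$, and $|\ell_\alpha\circ\tau_{s,s'}|\leq c_0$ on $D$ for some $c_0$. Put $\cF_s=c_sDo$. By \eqref{eq:four} we can also arrange that three flags taken from three different sets $\cF_s$ always form a generic triple. None of these choices involves $n$.

For large $n$, each map $\Phi_{s,s'}(v)=t_s\phi_{s,s'}(v)t_s^{-1}$ is a strict contraction of $D$ into itself. By construction,
\begin{equation}\label{eq:step}
s\,c_{s'}v\in c_s\,\Phi_{s,s'}(v)\,t_s\tau_{s,s'}(v)\,N\qquad(v\in D,\ s'\neq s^{-1}).
\end{equation}
In particular $s\cF_{s'}\subset\cF_s$.

Let $w=s_1\cdots s_m$ be a nonempty cyclically reduced word. As $D$ is complete, $\Phi_{s_1,s_2}\circ\cdots\circ\Phi_{s_m,s_1}$ has a fixed point $v$. Applying \eqref{eq:step} $m$ times gives
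\[
(c_{s_1}v)^{-1}\,w\,(c_{s_1}v)\in tN,\qquad t=t_{s_1}\tau_1\cdots t_{s_m}\tau_m,
\]
with $\tau_j\in L$ and $|\ell_\alpha(\tau_j)|\leq c_0$. This is the estimate in (i), with $\vartheta$ the proportion of letters equal to $a$ or $b$. For large $n$ it shows that $t\in L^+$, whatever $w$ is.

Now $\Ad(t)-1$ is invertible on each layer of the filtration of $N$ by height, so every element of $tN$ is conjugate to $t$ under $N$. Hence $w$ is conjugate to $t$, and $w^+=c_{s_1}vo\in\cF_{s_1}$. In particular $w\neq1$. This proves freeness and (i).

Any nontrivial $h\in F$ has a reduced expression $r_1\cdots r_j\,w\,r_j^{-1}\cdots r_1^{-1}$ with $w$ cyclically reduced. Then $h^+=r_1\cdots r_jw^+$ lies in $\cF_s$, where $s$ is the first letter of $h^\infty$. In (ii), let $e\in F$ be the centre of the tripod with ends $h_1^\infty,h_2^\infty,h_3^\infty$ in the Cayley tree. The three words $(e^{-1}h_ie)^\infty=e^{-1}h_i^\infty$ begin with different letters. So the flags $e^{-1}h_i^+$ form a generic triple, and therefore so do the $h_i^+$.
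\end{proof}

\noindent\emph{Step 3: unipotent elements in a closed subgroup.}

\begin{lemma}\label{lem:factor}
Let $\bH$ be a connected closed $K$-subgroup containing some $h\in L^+$, and put $\bS=(\bH\cap\bT)^\circ$.
\begin{enumerate}
\item[(i)] $\bS$ has a cocharacter $\mu$ with $\langle\alpha,\mu\rangle>0$ for all $\alpha\in\Delta$.
\item[(ii)] If $u\in N$ and $H$ meets $uP^-$, then $u\in H$. If $v\in N^-$ and $H$ meets $vP$, then $v\in H$.
\end{enumerate}
\end{lemma}

\begin{proof}
In setting (A) a power of $h$ lies in $S$. In setting (R) write $h=ma$. Then $a$ is the hyperbolic part of $h$, so it lies in $H$ and has a power in $S$. Either way $S$ contains an element $h'\in L^+$. The map $\chi\mapsto\log|\chi(h')|$ is a point of $X_*(\bS)\otimes\R$ on which all simple roots are positive. An integral multiple of a nearby rational point gives $\mu$.

The groups $\bN$ and $\bP^-$ are the groups $U_{\G}(\mu)$ and $P_{\G}(-\mu)$ defined by limits under conjugation by $\mu$. By \cite[Proposition 2.1.8]{cgp}, the set $U_{\bH}(\mu)P_{\bH}(-\mu)=(\bH\cap\bN)(\bH\cap\bP^-)$ is open in $\bH$, and so it is dense in $\bH$. It is also closed in $\bN\bP^-\cong\bN\times\bP^-$. Hence it equals $\bH\cap\bN\bP^-$. This gives the first half of (ii), and the second is symmetric.
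\end{proof}

\noindent\emph{Step 4: proof of Theorem \ref{thm:both}.}
Take $n$ large and $F$ as in Lemma \ref{lem:pp}. In setting (A), the elements $t$ in part (i) of that lemma satisfy conditions (a) and (b) of Proposition \ref{prop:A} once $n$ is large enough. For (a) this follows from the choice of $C$. For (b), note that $\iota$ fixes isolated roots, that $g$ is unbalanced, and that $p^{\Z}$ is closed in $(0,\infty)$.

Let $\Lambda\leq F$ be nonabelian, and let $\bH$ be the identity component of its Zariski closure. The group $\Lambda\cap H$ has finite index in $\Lambda$, so it contains non-commuting elements $h$ and $\delta$. In a free group this implies that the four words $(h^{\pm1})^\infty$ and $(\delta h^{\pm1}\delta^{-1})^\infty$ are distinct. By Lemma \ref{lem:pp}(ii), the triples $(h^+,h^-,\delta h^-)$ and $(h^-,h^+,\delta h^+)$ are generic.

After conjugating by an element of $G$, we may assume that $h\in L^+$, so that $h^+=o$ and $h^-=o^-$. The first triple gives $\delta o^-=uo^-$ with $u\in\Omega$. Applying $\omega^{-1}$ to the second gives $\delta o=vo$ with $v\in\omega\Omega\omega^{-1}$, so $v$ is a regular element of $N^-$. Thus $\delta\in uP^-\cap vP$, and $u,v\in H$ by Lemma \ref{lem:factor}. Proposition \ref{prop:A} or \ref{prop:R} now gives $\bH=\G$. \qed

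\section{Overgroups of a generic unipotent element}\label{sec:overgroups}

This section proves Proposition \ref{prop:A}. The field is algebraically closed, so we identify groups with their points. For a root $\gamma$ let $x_\gamma\colon K\to U_\gamma$ parametrize the root subgroup. For $\alpha\in\Delta$, the coordinates $\psi_{\alpha}\colon N\to K$ and $\psi_{-\alpha}\colon N^-\to K$ are homomorphisms.

\begin{lemma}\label{lem:torus}
A closed subgroup $Q$ containing $T$ and regular elements of both $N$ and $N^-$ is equal to $G$.
\end{lemma}

\begin{proof}
A closed $T$-stable subgroup of $N$ is the product of the root subgroups that it contains \cite[28.1]{humphreys}. Hence $Q\supset U_\alpha$ for all $\alpha\in\Delta$, and likewise $Q\supset U_{-\alpha}$. These subgroups generate $G$.
\end{proof}

We define $\Omega$ by removing two kinds of closed sets from the regular elements.

First, let $\alpha,\alpha'\in\Delta$ be adjacent. The root subgroups of $N$ other than $U_\alpha$, $U_{\alpha'}$ and $U_{\alpha+\alpha'}$ generate a normal subgroup. Since $\alpha-\alpha'$ is not a root, the structure constant of the pair $\alpha,\alpha'$ is $\pm1$. So in every characteristic the quotient is the Heisenberg group
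\[
(x,y,z)(x',y',z')=(x+x',\ y+y',\ z+z'+xy'),
\]
where $x,y,z$ have weights $\alpha,\alpha',\alpha+\alpha'$. For each adjacent pair we remove the set where $2z=xy$. For $\SL_3$ this is the set on which the triple ratio of $(o,o^-,uo^-)$ takes the value that it has on a conic.

Second, suppose that $\Delta$ is partitioned into blocks of pairwise non-adjacent roots, and that each $\alpha\in\Delta$ is given a power $q_\alpha$ of $p$ with $1\leq q_\alpha\leq C$. Consider the subgroup $R_0\leq N$ generated by the groups
\begin{equation}\label{eq:blocks}
\Big\{\prod_{\alpha\in J}x_\alpha(\xi^{q_\alpha}):\xi\in K\Big\},\qquad J\text{ a block}.
\end{equation}
There are only finitely many such $R_0$. For each of them we remove the closure of $\bigcup_{t\in T}tR_0t^{-1}$, unless that closure is all of $N$.

We have removed finitely many proper, closed, $T$-stable subsets. Hence $\Omega$ is nonempty, open and $T$-stable.

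Now let $H$ and $h$ be as in the proposition, and let $u\in H\cap\Omega$. Take $S$ and $\mu$ from Lemma \ref{lem:factor}. The centralizer of $\mu$ in $G$ is $T$, so $S$ is a maximal torus of $H$. By Lemma \ref{lem:torus} it is enough to show that $S=T$.

\begin{lemma}\label{lem:reductive}
The group $H$ is reductive.
\end{lemma}

\begin{proof}
Otherwise $H$ lies in a proper parabolic subgroup $Q$, by the Borel--Tits theorem \cite{bt}. A maximal torus of $Q$ containing $S$ is maximal in $G$ and centralizes $\mu$, so it is $T$. This contradicts Lemma \ref{lem:torus}.
\end{proof}

Thus $R=H\cap N$ and $H\cap N^-$ are the unipotent radicals of opposite Borel subgroups of $H$. Let $\Delta_H$ be the corresponding set of simple roots of $H$. For a root $\beta$ of $H$ let $y_\beta\colon K\to V_\beta$ parametrize the root subgroup. The $V_\beta$ with $\beta\in\Delta_H$ generate $R$. By $S$-equivariance, for a positive root $\beta$ of $H$ and a positive root $\gamma$ of $G$,
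\begin{equation}\label{eq:weight}
\text{the $\gamma$-coordinate of $y_\beta(\xi)$ is either $0$, or $c\,\xi^m$ with }\gamma|_S=m\beta .
\end{equation}
The same holds for negative roots.

Let $\alpha\in\Delta$. Since $\psi_\alpha(u)\neq0$, the homomorphism $\psi_\alpha$ is nontrivial on $V_\beta$ for some $\beta\in\Delta_H$. An additive monomial has degree a power of $p$. Hence, writing $\beta=f(\alpha)$,
\begin{equation}\label{eq:fold}
\psi_\alpha(y_{f(\alpha)}(\xi))=c_\alpha\xi^{q_\alpha},\qquad\alpha|_S=q_\alpha f(\alpha),
\end{equation}
with $c_\alpha\neq0$ and $q_\alpha$ a power of $p$. Because $\Delta_H$ is linearly independent, this defines a map $f\colon\Delta\to\Delta_H$. For the same reason, \eqref{eq:weight} shows that for $\beta\in\Delta_H$,
\begin{equation}\label{eq:support}
y_\beta(\xi)\text{ involves only roots whose support lies in }f^{-1}(\beta).
\end{equation}
If $f$ is injective, then $\dim S\geq|\Delta_H|\geq|\Delta|=\dim T$, and we are done. The next two lemmas prepare the proof of injectivity.

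\begin{lemma}\label{lem:adjacent}
Adjacent roots have different images under $f$.
\end{lemma}

\begin{proof}
Suppose that $\alpha,\alpha'$ are adjacent and $f(\alpha)=f(\alpha')=\beta$. By \eqref{eq:support}, the other simple root subgroups of $H$ map trivially to the Heisenberg quotient for $\alpha,\alpha'$. So the image of $R$ there is the image of $V_\beta$. By \eqref{eq:weight}, $y_\beta(\xi)$ maps to
\[
(c_\alpha\xi^{q},\ c_{\alpha'}\xi^{q'},\ c\,\xi^{q+q'}),\qquad q=q_\alpha,\quad q'=q_{\alpha'},
\]
for some $c\in K$. Compare third coordinates in $y_\beta(2)=y_\beta(1)^2$. Since $2^q=2^{q'}=2$ in $K$, we get $4c=2c+c_\alpha c_{\alpha'}$. Hence $2z=xy$ on all of $R$, which contradicts $u\in\Omega$.
\end{proof}

\begin{lemma}\label{lem:count}
The torus $S$ contains the image of $\gamma^\vee$ for every non-simple positive root $\gamma$ of $G$.
\end{lemma}

\begin{proof}
The support of a root is connected. So \eqref{eq:support} and Lemma \ref{lem:adjacent} give
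\[
y_\beta(\xi)=\prod_{\alpha\in f^{-1}(\beta)}x_\alpha(c_\alpha\xi^{q_\alpha})\qquad(\beta\in\Delta_H).
\]
Conjugation by a suitable element of $T$ makes all the $c_\alpha$ equal to $1$. Dividing the $q_\alpha$ in one fibre of $f$ by the least of them does not change the set $V_\beta$, because the Frobenius map is bijective on $K$. Within a fibre we have $q_\alpha/q_{\alpha'}=\ell_\alpha(h)/\ell_{\alpha'}(h)\leq C$, by \eqref{eq:fold} and (a). Therefore $R$ is $T$-conjugate to one of the groups $R_0$ defined by \eqref{eq:blocks}.

Since $R$ meets $\Omega$, the conjugation map $T\times R\to N$ must be dominant. It is constant on the orbits of the free action $(t,r)\mapsto(ts^{-1},srs^{-1})$ of $S$. Hence $\dim N\leq\dim T+\dim R-\dim S$, and so
\begin{equation}\label{eq:count}
\dim N-|\Delta|\leq\dim R-|\Delta_H|.
\end{equation}

Let $N'$ and $R'$ be the products of the non-simple positive root subgroups of $G$ and $H$ respectively. Their dimensions are the two sides of \eqref{eq:count}, and $N'=\bigcap_{\alpha\in\Delta}\ker\psi_\alpha$. A non-simple positive root $\beta$ of $H$ is not proportional to any $f(\alpha)$. So $\psi_\alpha$ vanishes on $V_\beta$, by \eqref{eq:weight} and \eqref{eq:fold}. Thus $R'\subset N'$, and \eqref{eq:count} forces $R'=N'$.

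The same inclusion, with the same dimensions, holds for negative roots. So $H$ contains $U_\gamma$ and $U_{-\gamma}$ for each non-simple positive root $\gamma$. The group that they generate contains the image of $\gamma^\vee$.
\end{proof}

We can now finish the proof of Proposition \ref{prop:A}. Suppose that $f(\alpha)=f(\alpha')$ with $\alpha\neq\alpha'$. The nonzero character $\chi=q_{\alpha'}\alpha-q_\alpha\alpha'$ is trivial on $S$. By Lemma \ref{lem:count} it is orthogonal to every non-simple positive root.

\emph{Case 1: $\alpha$ and $\alpha'$ are both isolated.} Then $\ell_\alpha(h)/\ell_{\alpha'}(h)=q_\alpha/q_{\alpha'}\in p^{\Z}$, contrary to (b).

\emph{Case 2: they lie in different components, and $\alpha$, say, has a neighbour $\alpha''$.} The reflection $\gamma$ of $\alpha''$ in $\alpha$ is a non-simple positive root. It is orthogonal to $\alpha'$ but not to $\alpha$, so it is not orthogonal to $\chi$.

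\emph{Case 3: they lie in the same component.} By Lemma \ref{lem:adjacent} this component has at least three nodes, so it contains a path $\alpha_1,\alpha_2,\alpha_3$. The span of its non-simple positive roots contains $\alpha_3=(\alpha_1+\alpha_2+\alpha_3)-(\alpha_1+\alpha_2)$. It also contains the sum of any two adjacent simple roots, and hence every simple root of the component. So $\chi$ is orthogonal to itself.

All three cases are impossible. Thus $f$ is injective, and Proposition \ref{prop:A} and Theorem \ref{thm:lox} are proved. \qed

\section{Arbitrary fields and dense subgroups}\label{sec:fields}

To apply Theorem \ref{thm:lox} we must find a suitable absolute value and a loxodromic element. For Theorem \ref{thm:fields} we use the following standard fact.

\begin{lemma}\label{lem:split}
Let $k$ be an infinite finitely generated field and $k_1/k$ a finite separable extension. There are a finite Galois extension $k'/k$ containing $k_1$, a discrete valuation $\nu$ on $k'$, and $c\in k'$, such that $\nu(c)=-1$ and $\nu(\sigma c)=0$ for all $\sigma\neq1$ in $\Gal(k'/k)$.
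\end{lemma}

\begin{proof}
The prime field is perfect, so $k$ is finite and separable over the fraction field $E$ of a ring $\mathcal{O}$ that is either $\Z$ or a polynomial ring in one variable over a field. Let $k'$ be the Galois closure of $k_1$ over $E$. Choose a nonzero primitive element of $k'/E$ whose minimal polynomial $\varphi$ has coefficients in $\mathcal{O}$, and let $D\neq0$ be the discriminant of $\varphi$. Then
\[
\varphi(\varphi(0)Dy)=\varphi(0)\big(1+Dy\,\varphi_1(y)\big)
\]
for a nonzero polynomial $\varphi_1$ over $\mathcal{O}$. For $y\in\mathcal{O}$ of large size or degree, the second factor is neither zero nor a unit. Let $\pi$ be a prime dividing it. Then $\pi\nmid D$, so $\varphi$ has a simple root modulo $\pi$.

By Hensel's lemma $k'$ embeds in the completion $E_\pi$. Let $\nu$ be the induced valuation. Its decomposition group in $\Gal(k'/E)$ is trivial, so its Galois conjugates are pairwise inequivalent. Weak approximation provides $c$.
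\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fields}]
Assume that $k$ is not algebraic over a finite field. Let $\bT$ now denote a maximal torus of $\G$ defined over $k$ \cite[18.2]{borel}. After passing to a subfield we may assume that $k$ is finitely generated and infinite. Then $\G(k)$ is dense \cite[18.3]{borel}.

Apply Lemma \ref{lem:split} with $k_1$ a splitting field of $\bT$, and extend the absolute value $e^{-\nu}$ to an algebraic closure $K$ of $k'$. Choose a cocharacter $\mu$ of $\bT$ whose values on the simple roots are proportional to distinct primes different from $p$. Put
\[
g=\prod_{\sigma\in\Gal(k'/k)}\sigma(\mu(c))\in\bT(k).
\]
For each root $\alpha$ we have $\alpha(g)=\prod_\sigma(\sigma c)^{\langle\alpha,\sigma\mu\rangle}$, so $\log|\alpha(g)|=\langle\alpha,\mu\rangle$. Hence $g$ is loxodromic and unbalanced. Theorem \ref{thm:lox} applies with $\Gamma=\G(k)$.
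\end{proof}

\noindent\emph{Remark.} Suppose that $\G$ is defined over $\Q$ and $U=\G(\R)$ is compact. Closed subgroups of $U$ are algebraic, so a strongly dense free subgroup of $\G(\Q)$ has abelian point stabilizers on $U/V$ for every proper closed subgroup $V$. The simultaneous paradoxical decompositions of \cite[\S5]{bggt} can therefore be realized by two rational elements.

\medskip
For real groups we use Benoist's theorem \cite{benoist} that the limit cone of a dense subgroup of a real semisimple group has nonempty interior. We need it in the following form.
\begin{itemize}
\item[$(*)$] In setting (R), a dense subgroup of $G$ contains a conjugate of an element $ma\in L^+$ such that $\log a$ avoids any prescribed finite union of hyperplanes in the Lie algebra of $A$.
\end{itemize}

\begin{proof}[Proof of Theorem \textup{\ref{thm:dense}(ii)}]
Since $\G$ is quasi-split, $\bL$ is a maximal torus. Every element of $L^+$ is therefore loxodromic in $\G(\C)$. By hypothesis, each factor of type $A_1$ of $\G_{\C}$ is defined and split over $\R$. So the failure of $ma$ to be unbalanced confines $\log a$ to finitely many hyperplanes. Apply $(*)$ and Theorem \ref{thm:lox}.
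\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:dense}(i)}]
In characteristic zero $\Gamma$ has a finitely generated dense subgroup \cite[Theorem 3]{tits}. Adjoining the given element $\gamma$, we may assume that $\Gamma$ is finitely generated, and then that the ground field is too. Embed this field in $\C$ in such a way that $\tr\Ad(\gamma)$ is not real.

Regard $\G(\C)$ as a real algebraic group, and let $\fh$ be the Lie algebra of the real Zariski closure of $\Gamma$. It is nonzero because $\Gamma$ is infinite. The complex subspaces $\fh+i\fh$ and $\fh\cap i\fh$ of the complex simple Lie algebra $\fg$ of $\G$ are $\Gamma$-stable, so they are ideals. Hence $\fh$ is either $\fg$ or a real form of $\fg$. In the second case $\tr\Ad(\gamma)$ would be real.

So $\Gamma$ is dense in the real group $\G(\C)$. By $(*)$ it contains a loxodromic element, and Theorem \ref{thm:lox} applies.
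\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:dense}(iv)}]
The entries of $\Gamma$ lie in a finitely generated field, and only finitely many roots of unity have degree at most $3$ over such a field. By density, some $g\in\Gamma$ has distinct eigenvalues that are not all roots of unity. By \cite[Lemma 4.1]{tits}, the field generated by the entries of $\Gamma$ and these eigenvalues embeds in a local field in which one of the eigenvalues has absolute value different from $1$.

Since $\det g=1$, either $g$ or $g^{-1}$ is proximal, that is, it has a single eigenvalue of largest absolute value. Now \cite[Proposition 3.11]{tits} states that an irreducible, Zariski connected linear group over a local field with a diagonalizable proximal element contains an element $g'$ such that both $g'$ and $g'^{-1}$ are proximal. In dimension three such a $g'$ is loxodromic, and Theorem \ref{thm:lox} applies.
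\end{proof}

\section{Real groups that are not quasi-split}\label{sec:real}

It remains to prove Proposition \ref{prop:R}. Theorem \ref{thm:dense}(iii) then follows from Theorem \ref{thm:both} and $(*)$, the quasi-split case being covered by part (ii).

Let $\fg,\fl,\fn,\fa$ be the Lie algebras of $G,L,N,A$. Let $\theta$ be a Cartan involution fixing $M$ and acting by $-1$ on $\fa$. For nonzero $E$ in a restricted root space $\fg_\alpha$, let $E^*$ be the multiple of $\theta E$ with $[E,E^*]=\alpha^\vee$. It is a rational function of $E$. Let $\eta\in\fa$ be given by $\alpha(\eta)=2$ for all $\alpha\in\Delta$, and write $\eta=\sum_{\alpha\in\Delta}n_\alpha\alpha^\vee$, with all $n_\alpha>0$.

Fix nonzero $E_\alpha\in\fg_\alpha$ for $\alpha\in\Delta$. The $E_\alpha$ and $E_\alpha^*$ satisfy the Serre relations. They therefore generate a split simple subalgebra $\fg_{\mathrm{sp}}$ with Cartan subalgebra $\fa$, simple roots $\Delta$, and the same Weyl group $W$ as $\fg$.

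For $X\in\fn$ let $X_\alpha$ be its component in $\fg_\alpha$, and let $X_j$ be the sum of its components of height $j$. Call $X$ regular if $\exp X$ is. In that case put $Y=\sum_{\alpha\in\Delta}n_\alpha X_\alpha^*$, so that $(X_1,\eta,Y)$ is an $\mathfrak{sl}_2$-triple. Define two subalgebras:
\begin{itemize}
\item $\fs(X)$, generated by $Y$ and all the $X_j$;
\item $\fk(X)$, generated by $X_\alpha$ and $\theta X_\alpha$ for all positive restricted roots $\alpha$.
\end{itemize}
Both are equivariant under $L$.

\begin{lemma}\label{lem:s}
The regular $X$ for which $\fs(X)\cap\fl$ projects onto $\fa$ form a nonempty Zariski open set.
\end{lemma}

\begin{proof}
The space $\fs(X)\cap\fl$ is spanned by the iterated brackets of the generators that have total height zero. These are rational functions of $X$, so the condition is open.

Apply Proposition \ref{prop:A}, over $\C$ and with $C=1$, to the group with Lie algebra $\fg_{\mathrm{sp}}\otimes\C$. Choose $X\in\fg_{\mathrm{sp}}\cap\fn$ with $\exp X$ in the resulting open set. Then $\fs(X)\subset\fg_{\mathrm{sp}}$. As $\fs(X)$ is generated by nilpotent elements, it is the Lie algebra of a connected algebraic subgroup. That subgroup contains $\exp X$, the regular element $\exp Y$, and $\exp\eta$. So $\fs(X)=\fg_{\mathrm{sp}}\supset\fa$.
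\end{proof}

\begin{lemma}\label{lem:k}
The $X$ for which $\fk(X)=\fg$ form a nonempty Zariski open set.
\end{lemma}

\begin{proof}
Openness is clear, so we need one example. Take $X_\alpha=E_\alpha$ for $\alpha\in\Delta$. Then $\fk=\fk(X)$ is $\theta$-stable and contains $\fg_{\mathrm{sp}}$, so it is stable under representatives of $W$. Write $\fk_\beta=\fk\cap\fg_\beta$. The spaces $\fg_{\pm\beta}$ with $\beta\in\Delta$ generate $\fg$. So it suffices to achieve $\fk_\beta=\fg_\beta$ for one simple root $\beta$ in each $W$-orbit.

Let $\kappa(\beta)$ be one more than the number of non-simple positive roots in $W\beta$. The components of $X$ at these roots are still free, and the representatives of $W$ carry them into $\fg_\beta$. So we can make $\fk_\beta$ contain $E_\beta$ and any $\kappa(\beta)-1$ further vectors of our choice. This can be done independently for the different orbits, and it suffices whenever $\dim\fg_\beta\leq\kappa(\beta)$.

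The table lists the simple real Lie algebras of real rank $d\geq3$ that are not quasi-split, with their orbits of simple roots of multiplicity greater than one \cite[Chapter X]{helgason}. By hypothesis $r\leq2d$.

\begin{center}
\begin{tabular}{|l|l|l|l|l|}
\hline
$\fg$ & type & orbit & $\dim\fg_\beta$ & $\kappa(\beta)$\\
\hline
$\mathfrak{sl}_{d+1}(\mathbb{H})$ & $A_d$ & all roots & $4$ & $1+d(d-1)/2$\\
$\mathfrak{so}(r,d)$ & $B_d$ & $\pm e_i$ & $r-d$ & $d$\\
$\mathfrak{so}^*(4d)$ & $C_d$ & $\pm e_i\pm e_j$ & $4$ & $1+(d-1)^2$\\
$\mathfrak{sp}(d,d)$ & $C_d$ & $\pm e_i\pm e_j$ & $4$ & $1+(d-1)^2$\\
 & & $\pm2e_i$ & $3$ & $d$\\
$\mathfrak{su}(r,d)$, $r>d+1$ & $BC_d$ & $\pm e_i\pm e_j$ & $2$ & $1+(d-1)^2$\\
 & & $\pm e_i$ & $2(r-d)$ & $d$\\
$\mathfrak{sp}(r,d)$, $r>d$ & $BC_d$ & $\pm e_i\pm e_j$ & $4$ & $1+(d-1)^2$\\
 & & $\pm e_i$ & $4(r-d)$ & $d$\\
$\mathfrak{so}^*(4d+2)$ & $BC_d$ & $\pm e_i\pm e_j$ & $4$ & $1+(d-1)^2$\\
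 & & $\pm e_i$ & $4$ & $d$\\
$E_{7(-5)}$, $E_{8(-24)}$ & $F_4$ & short roots & $4$, $8$ & $11$\\
$E_{7(-25)}$ & $C_3$ & $\pm e_i\pm e_j$ & $8$ & $5$\\
\hline
\end{tabular}
\end{center}

The inequality $\dim\fg_\beta\leq\kappa(\beta)$ holds except possibly in two cases.

\emph{Case 1: the orbit $\pm e_i$ in type $BC_d$.} Here $\fg$ is the Lie algebra of a Hermitian or skew-Hermitian form over $\mathbb{D}=\C$ or $\mathbb{H}$. Its anisotropic part has dimension $m\leq d$ over $\mathbb{D}$, where $m=r-d$ or $m=1$. We already have $\fk\supset\fg_{e_i-e_j}$ for $i\neq j$, and these spaces generate $\mathfrak{sl}_d(\mathbb{D})$. This algebra acts by left multiplication on $\bigoplus_i\fg_{e_i}$, which is the space of $d\times m$ matrices over $\mathbb{D}$, with $\fg_{e_i}$ as the $i$th row. Composing two elementary matrices shows that $\fk_{e_d}$ is a left $\mathbb{D}$-subspace of $\mathbb{D}^m$. Since $m\leq d=\kappa(e_d)$, we can make it the whole space.

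\emph{Case 2: $E_{7(-25)}$.} We can arrange that $\dim\fk_\beta\geq5$ for all short roots $\beta$. Let $\alpha=e_1-e_2$ and $\beta=e_2-e_3$, and take a nonzero $Z\in\fg_{\alpha+\beta}$. For nonzero $E\in\fg_\alpha$ we have $[E,Z]=0$, and hence $[E,[E^*,Z]]=Z$. So the linear map $E\mapsto[\theta E,Z]$ from $\fg_\alpha$ to $\fg_\beta$ is injective. As $5+5>8$, it sends some nonzero $E\in\fk_\alpha$ into $\fk_\beta$. Then $Z\in\fk$. Thus $\fk$ contains $\fg_{\alpha+\beta}$, and so all short root spaces.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:R}]
Let $\Omega$ consist of the elements $\exp X$ with $X$ in both of the open sets just found. It is stable under $L$. Let $\bH$ be as in the proposition, with real Lie algebra $\fh$, and let $\exp X\in H\cap\Omega$. Then $X\in\fh$. Take $\bS$ and $\mu$ from Lemma \ref{lem:factor}. A split torus centralizing $\mu$ lies in $\bL$, and hence in $\bT$. So $\bS$ is a maximal split torus of $\bH$.

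The group $\bH$ is reductive, as in Lemma \ref{lem:reductive}. Indeed, otherwise it lies in a proper parabolic $\R$-subgroup \cite{bt}. That subgroup contains $\mu$, and hence $\bT$. So its Lie algebra is the sum of $\fl$ and some full restricted root spaces. The two regular elements force it to contain $\fg_{\pm\alpha}$ for all $\alpha\in\Delta$, which is absurd.

It follows that $\fh$ has an $\fh$-stable complement in $\fg$. This has the following consequence.
\begin{itemize}
\item[$(\dagger)$] If $(E,\zeta,E')$ is an $\mathfrak{sl}_2$-triple in $\fg$ with $E,\zeta\in\fh$, then $E'\in\fh$.
\end{itemize}
To see this, note that the component of $E'$ in the complement has weight $-2$ and commutes with $E$, so it is zero.

For $\alpha\in\Delta$, the projection $\fn\to\fg_\alpha$ vanishes on $[\fn,\fn]$ but not on $X$. The algebra $\fh\cap\fn$ is generated by the simple restricted root spaces of $\fh$. So the projection is nonzero on one of these, and $\alpha$ restricts to a simple restricted root of $\fh$. Choose an element of $\fa\cap\fh$ on which all simple restricted roots of $\fh$ take the value $2$. It must be $\eta$. Hence $\fh$ contains $\eta$ and each $X_j$, and by $(\dagger)$ it contains $Y$. Thus $\fs(X)\subset\fh$.

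By Lemma \ref{lem:s}, $\fh\cap\fl$ now projects onto $\fa$. An algebraic subalgebra contains the hyperbolic parts of its elements, so $\fa\subset\fh$. Consequently every $X_\alpha$ lies in $\fh$, and so does every $\theta X_\alpha$, by $(\dagger)$. Therefore $\fh\supset\fk(X)=\fg$.
\end{proof}

\end{document}
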